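# Short proofs for zero-temperature fluctuations in the Edwards–Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arguin, Newman, Stein and Wehr showed that the energy difference in a cube between ground states from two incongruent excitation metastates has variance at least proportional to the volume. Their argument treats the energy in the cube as a minimum, which requires including the relaxation energy of the exterior. For that energy we prove the bound in every dimension and for every continuous coupling law of finite variance, using one trial-state inequality and one Cauchy–Schwarz inequality.

For the energy as printed, without the exterior term, the published argument has a gap. We prove the printed statement for all laws when $d=2$, and for all symmetric unimodal laws, including the Gaussian, in every dimension. In both cases we show that the incongruence hypothesis cannot hold. For unimodal laws the translation-covariant ground-state metastate is in fact unique. We do not prove the printed statement for non-unimodal laws in $d\ge3$.

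## 1. Setting and results

### 1.1 Excitation metastates

The couplings $J=(J_e)$ on the edges of $\mathbb Z^d$, $d\ge2$, are i.i.d. Their law $\nu$ has no atoms and has finite variance. For a finite set $\Lambda$, let $E(\Lambda)$ and $\partial\Lambda$ be the sets of edges with two endpoints, respectively one endpoint, in $\Lambda$. Write $J_\Lambda=(J_e)_{e\in E(\Lambda)}$, put $\sigma_e=\sigma_x\sigma_y$ for $e=\{x,y\}$, and set
$$H_{\Lambda,J}(\sigma)=-\sum_{e\in E(\Lambda)}J_e\sigma_e .$$
A *ground state* is a configuration with $\sum_{e\in\partial D}J_e\sigma_e\ge0$ for every finite $D$. From now on $\Lambda=[-L,L]^d\cap\mathbb Z^d$ with $L\ge1$.

An excitation metastate [1, Section 5] gives a random ground state $\sigma$. For each $\Lambda$ it also gives a random function $U:\{\pm1\}^\Lambda\to\mathbb R$, normalized by $\min U=0$. On a large torus, $U(\eta)$ is, up to a constant, the least energy of the edges outside $E(\Lambda)$ when the spins in $\Lambda$ equal $\eta$. In the notation of [1], $U(\eta)-U(\eta')$ is $\Delta E_\Lambda(\eta,\eta')$ at $J_\Lambda=0$. We use only the following properties.

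* **(M1)** The law of $(J,\sigma)$ is translation invariant, and $\sigma$ is a.s. a ground state for $J$.
* **(M2)** The restriction $\sigma|_\Lambda$ minimizes $H_{\Lambda,J}+U$. The conditional law of $U$ given $J$ does not depend on $J_\Lambda$.
* **(M3)** $0\le U\le 2\sum_{e\in\partial\Lambda}|J_e|$.

Properties (M1) and (M2) are the support, translation covariance and coupling covariance in [1, Definition 5.2]. Property (M3) holds on the torus because $\eta$ meets the exterior only through $\partial\Lambda$, and it passes to the limit. It is used only in Section 3.

Sample $(\sigma,U)$ and $(\sigma',U')$ from two excitation metastates, independently given $J$. Put
$$p_e(J)=\mathbb E[\sigma_e\mid J],\qquad q_e(J)=\mathbb E[\sigma'_e\mid J].$$
The incongruence hypothesis [1, Assumption 5.4] is
$$\mathbb P(p_e\ne q_e)>0\quad\text{for some edge }e. \tag{I}$$

### 1.2 The theorem of [1] and its two readings

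Theorem 5.5 of [1] assumes that $\nu$ is symmetric with a finite fourth moment. It states that (I) implies $\operatorname{Var}G_\Lambda\ge c|\Lambda|$, where
$$G_\Lambda=H_{\Lambda,J}(\sigma)-H_{\Lambda,J}(\sigma').$$

The proof of its differentiation lemma [1, Lemma 5.3] changes one coupling, so that $(J,\sigma)$ becomes $(\tilde J,\tilde\sigma)$. It then asserts, "by the definition of the ground state energy", that
$$H_{\Lambda,\tilde J}(\tilde\sigma)\le H_{\Lambda,\tilde J}(\sigma). \tag{1}$$
But $\tilde\sigma$ minimizes $H_{\Lambda,\tilde J}+U$, and need not minimize $H_{\Lambda,\tilde J}$.

To see the effect, replace $\Lambda$ by a single edge $e$ and let $U(\eta)=u(1+\eta_e)$, where $u>0$ has a continuous density $\gamma$. Then $\sigma_e=\operatorname{sgn}(J_e-u)$, and (1) fails when $0<\tilde J_e<u<J_e$. The energy $H(\sigma)=-J_e\sigma_e$ jumps at $J_e=u$, and
$$\frac{d}{dt}\,\mathbb E[H(\sigma)\mid J_e=t]=-\mathbb E[\sigma_e\mid J_e=t]-2t\gamma(t).$$
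The calculation in [1] omits the last term. In a cube, such jumps can occur whenever the droplet that flips reaches the boundary.

The quantity for which the reasoning of [1] is valid is the difference of the two minima:
$$F_\Lambda=\min(H_{\Lambda,J}+U)-\min(H_{\Lambda,J}+U')=G_\Lambda+U(\sigma|_\Lambda)-U'(\sigma'|_\Lambda).$$
This is also the zero-temperature form of the free energy difference of [2], which [1] sets out to extend. Indeed, if $\Gamma$ is the Gibbs measure on the torus, then $\beta^{-1}\log\Gamma(\exp\beta H_{\Lambda,J})\to\min(H_{\Lambda,J}+U)$ as $\beta\to\infty$.

### 1.3 Results

**Theorem A.** *If (I) holds, there is $c>0$ such that $\operatorname{Var}F_\Lambda\ge c|\Lambda|$ for every $L\ge1$.*

Call $\nu$ *symmetric unimodal* if it has an even density that is nonincreasing on $(0,\infty)$. The centered Gaussian, uniform and Laplace laws are examples.

**Theorem B.** *Hypothesis (I) cannot hold in either of the following cases. In particular, Theorem 5.5 of [1] holds in these cases exactly as printed.*

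1. *$d=2$ and $\nu$ is arbitrary.*
2. *$d$ is arbitrary and $\nu$ is symmetric unimodal. In this case exactly one law of $(J,\sigma)$ satisfies (M1).*

**What is not proved.** I do not prove the bound for $G_\Lambda$ when $d\ge3$ and $\nu$ is not unimodal. If one grants (1), Section 2 applies word for word to $G_\Lambda$ for all $d$ and $\nu$. It therefore needs nothing beyond what [1] uses, but (1) does not follow from the definition of a ground state.

### 1.4 Earlier work and what is new

The proof in [1] combines the differentiation lemma with a block martingale argument. That argument is sketched in [1], carried out at positive temperature in [2], and goes back to Aizenman and Wehr [3].

For Gaussian couplings and a weaker incongruence hypothesis, Arguin, Newman and Stein [4] bound $\operatorname{Var}G_\Lambda$ below by a constant. They obtain $c|\Lambda|^{1-\alpha}$ if disorder chaos is absent at scale $\alpha$. Newman and Stein [5] give a volume-order bound for incongruent ground states by a much longer route, which first excludes space-filling critical droplets. They deduce uniqueness of the metastate for $d=2$.

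The proof of Theorem A below uses no derivatives, martingale decomposition or critical droplets. It needs neither symmetry of $\nu$ nor a fourth moment. Testing against independent local functions of the disorder is in the spirit of Wehr and Aizenman [6]. The antisymmetric test function is the standard device of Stein's exchangeable pairs.

Theorem B(1) is the Aizenman–Wehr phenomenon (see also [5]), and only the short derivation is offered as new. To my knowledge, Theorem B(2) is new for $d\ge3$. It says that the metastate is unique, not that it is supported on a single pair of ground states. Its proof combines the classical gauge transformation with Maurey's concentration argument [7], and is independent of Sections 2 and 3.

## 2. The variance bound

Let $f_\Lambda(J)=\mathbb E[F_\Lambda\mid J]$. Since $\min U=\min U'=0$, we have $|F_\Lambda|\le2\sum_{e\in E(\Lambda)}|J_e|$, so $F_\Lambda\in L^2$. Write $\mathbb E_e$ for conditional expectation given all couplings other than $J_e$.

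**Lemma 1.** *Suppose (I) holds at $e$. There are a cube $B$ with $e\in E(B)$, a function $\psi$ of $J_B$, and a square-integrable function $h$ of the couplings other than $J_e$, such that*
$$|\psi|\le1,\qquad \mathbb E_e\psi=0,\qquad \delta:=\mathbb Eh>0,\qquad \mathbb E_e[\psi f_\Lambda]\ge h\quad\text{whenever }\Lambda\supset B.$$
*The same holds for every translate of $(e,B,\psi,h)$.*

*Proof.* Obtain $\tilde J$ from $J$ by resampling $J_e$ independently of everything else. Given the other couplings, the pair $(J,\tilde J)$ is exchangeable.

*Step 1: a trial state.* Let $e\in E(\Lambda)$. Using $\sigma$ as a trial state for $\tilde J$ gives
$$\min(H_{\Lambda,\tilde J}+U)\le\min(H_{\Lambda,J}+U)-(\tilde J_e-J_e)\sigma_e .$$
Put $w(J)=\mathbb E[\min(H_{\Lambda,J}+U)\mid J]$, and define $w'$ in the same way from $U'$. Condition on $(J,\tilde J)$. By (M2) the left side becomes $w(\tilde J)$, so
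$$w(J)-w(\tilde J)\ge(\tilde J_e-J_e)\,p_e(J).$$
The same inequality for the second metastate, with $J$ and $\tilde J$ exchanged, is $w'(\tilde J)-w'(J)\ge(J_e-\tilde J_e)\,q_e(\tilde J)$. Adding the two gives
$$f_\Lambda(J)-f_\Lambda(\tilde J)\ \ge\ Z:=(\tilde J_e-J_e)\bigl(p_e(J)-q_e(\tilde J)\bigr). \tag{2}$$
The variable $Z$ lies in $L^2$ and does not depend on $\Lambda$.

*Step 2: $\mathbb P(Z>0)>0$.* By (I), for some rational $r$, one of the sets $\{q_e<r<p_e\}$ and $\{p_e<r<q_e\}$ has positive probability. Call it $A$. The event $\{J\in A,\ \tilde J\in A\}$ has probability $\mathbb E[(\mathbb E_e1_A)^2]>0$. On this event $p_e(J)-q_e(\tilde J)$ has a fixed nonzero sign. By exchangeability and the absence of atoms, $\tilde J_e-J_e$ has that sign on half of the event.

*Step 3: the test function.* Approximate $\{Z>0\}$ by an event that depends on finitely many couplings. This gives a cube $B$ containing $e$ and an indicator $\chi(J,\tilde J)$, depending only on $(J_B,\tilde J_B)$, with $\mathbb E[\chi Z]>0$. Set
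$$\psi=\mathbb E\bigl[\chi(J,\tilde J)-\chi(\tilde J,J)\bigm|J\bigr],\qquad h=\mathbb E_e[\chi Z].$$
Then $|\psi|\le1$. Exchangeability gives $\mathbb E_e\psi=0$ and, together with (2),
$$\mathbb E_e[\psi f_\Lambda]=\mathbb E_e\bigl[\chi(J,\tilde J)\,\bigl(f_\Lambda(J)-f_\Lambda(\tilde J)\bigr)\bigr]\ge h .$$
Inequality (2) holds at every edge of $\Lambda$, and $p,q$ are translation covariant by (M1). This proves the claim about translates. ∎

**Proof of Theorem A.** Let $B$ have $\ell$ sites per side, and suppose $2L+1\ge\ell$. Pack $\Lambda$ with a grid of
$$n=\lfloor(2L+1)/\ell\rfloor^d\ge(2\ell)^{-d}|\Lambda|$$
disjoint translates of $B$. Let $e_i,\psi_i,h_i$ be the corresponding translates of $e,\psi,h$. The $\psi_i$ are independent, centered and bounded by $1$. By Lemma 1 and Cauchy–Schwarz,
$$n\delta\le\operatorname{Cov}\Bigl(F_\Lambda,\sum_{i=1}^n\psi_i\Bigr)\le\sqrt{n\operatorname{Var}F_\Lambda}.$$
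Hence $\operatorname{Var}F_\Lambda\ge\delta^2(2\ell)^{-d}|\Lambda|$.

For the finitely many smaller cubes it suffices to show that $F_\Lambda$ is not a.s. constant. By (I) and (M1), with positive probability $\sigma_b\ne\sigma'_b$ for some $b\in E(\Lambda)$. On that event, $F_\Lambda$ equals one of finitely many nonconstant affine functions of $J_\Lambda$, determined by $(U,U')$. By (M2), $J_\Lambda$ is independent of $(U,U')$. Since $\nu$ has no atoms, each of these functions takes any given value with probability zero. ∎

## 3. Two dimensions: proof of Theorem B(1)

Suppose that $d=2$ and (I) holds, and keep the notation above. For $0\le t\le1$ let
$$\rho_t=\prod_{i=1}^n(1+t\psi_i).$$
This is a nonnegative function of $J_\Lambda$, with $\mathbb E\rho_t=1$ and $\mathbb E\rho_t^2\le\exp(nt^2)$.

By (M3), $|f_\Lambda|\le2\sum_{b\in\partial\Lambda}|J_b|$. This bound is independent of $\rho_t$, so
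$$|\mathbb E[\rho_tf_\Lambda]|\le2|\partial\Lambda|\,\mathbb E|J_e|\le C\sqrt n, \tag{3}$$
with $C$ independent of $L$ and $t$.

Neither $h_i$ nor any $\psi_k$ with $k\ne i$ depends on $J_{e_i}$, and $\mathbb E_{e_i}\psi_i=0$. Lemma 1 therefore gives
$$
\begin{aligned}
\frac d{dt}\mathbb E[\rho_tf_\Lambda]
&=\sum_i\mathbb E\Bigl[\psi_if_\Lambda\prod_{k\ne i}(1+t\psi_k)\Bigr]
\ \ge\ \sum_i\mathbb E\Bigl[h_i\prod_{k\ne i}(1+t\psi_k)\Bigr]\\
&=\mathbb E\Bigl[\rho_t\sum_ih_i\Bigr]
\ \ge\ n\delta-\exp(nt^2/2)\,\Bigl\|\sum_ih_i-n\delta\Bigr\|_2 .
\end{aligned}
$$
The last norm is $o(n)$, by the mean ergodic theorem for the i.i.d. couplings under shifts by $\ell\mathbb Z^2$.

Fix $\lambda>0$, integrate over $0\le t\le\lambda/\sqrt n$, use (3), and let $L\to\infty$. This gives $\lambda\delta\le2C$. Since $\lambda$ is arbitrary, this is a contradiction. ∎

## 4. Unimodal couplings: proof of Theorem B(2)

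We show that all boundary conditions give nearly the same spatial averages. We use two textbook inequalities.

* **Prékopa–Leindler** [8]. If $u,v,k\ge0$ are integrable on $\mathbb R^N$ and $k(\frac{y+z}2)\ge\sqrt{u(y)v(z)}$ for all $y,z$, then $(\int k)^2\ge\int u\int v$.
* **Bounded differences** [9]. If a function $X$ of $N$ independent signs changes by at most $a$ when one sign is flipped, then $\mathbb E\exp(\lambda(X-\mathbb EX))\le\exp(\lambda^2a^2N/8)$ for all real $\lambda$.

Let $\phi(J,\sigma)$ be bounded, Lipschitz in $J$, and dependent only on the couplings and spins in a fixed cube $Q$. Let $S(J,\sigma)$ be the sum of the translates of $\phi$ by all $x$ with $Q+x\subset\Lambda$.

For a spin configuration $\xi$ on the outer neighbors of $\Lambda$, let $\sigma^\xi$ be the a.s. unique minimizer of the energy in $\Lambda$ with boundary condition $\xi$. Put $S^\xi=S(J,\sigma^\xi)$. Constants $C$ below depend only on $\phi$, $\nu$ and $d$.

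**Proposition 2.** *If $\nu$ is symmetric unimodal, then*
$$\mathbb E\bigl[\max_\xi S^\xi-\min_\xi S^\xi\bigr]\le C\sqrt{|\Lambda|\,|\partial\Lambda|}.$$

*Proof.* Slicing the region under the density horizontally writes $\nu$ as a mixture of uniform laws on symmetric intervals (Khinchin's representation). So we may take $J_e=R_eV_e$, with all factors independent, $R_e>0$, and $V_e$ uniform on $[-1,1]$. Then $\mathbb ER_e^2=3\,\mathbb EJ_e^2<\infty$. We condition on $R=(R_e)$ until the last line of the proof.

*Step 1: gauge transformation.* Let $\bar E=E(\Lambda)\cup\partial\Lambda$ and
$$\mathcal C=\Bigl\{K\in\mathbb R^{\bar E}:\ \sum_{e\in\partial D}K_e\ge0\text{ for all }D\subset\Lambda\Bigr\}.$$
For $s\in\{\pm1\}^\Lambda$, extended by $\xi$, write $Js=(J_es_e)_{e\in\bar E}$. Almost surely, $\sigma^\xi=s$ if and only if $Js\in\mathcal C$. By symmetry $Js$ has the same law as $(J_e)_{e\in\bar E}$. Hence, for every Borel set $A$,
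$$\mathbb P(\sigma^\xi=s,\ J\sigma^\xi\in A)=\mathbb P\bigl((J_e)_{e\in\bar E}\in A\cap\mathcal C\bigr).$$
The right side depends on neither $s$ nor $\xi$. So, for every $\xi$, the variable $S^\xi$ has the law of $S(Ks,s)$. Here $s$ is uniform on $\{\pm1\}^\Lambda$, and $K$ is an independent copy of the couplings conditioned to lie in $\mathcal C$. Since $S$ involves no boundary edge, this law does not depend on $\xi$.

*Step 2: convexity.* Substitute $K_e=R_e(1-2z_e^2)$ with $z_e\in(0,1)$. The density $g$ of $z$ is proportional to $\prod_ez_e$ on the set
$$\Bigl\{z\in(0,1)^{\bar E}:\ 2\sum_{e\in\partial D}R_ez_e^2\le\sum_{e\in\partial D}R_e\text{ for all }D\subset\Lambda\Bigr\},$$
and is zero elsewhere. This set is convex. For $a,b\in(0,1)$,
$$\frac{4ab}{(a+b)^2}=1-\frac{(a-b)^2}{(a+b)^2}\le\exp\Bigl(-\frac{(a-b)^2}4\Bigr).$$
Therefore, for all $y,z$,
$$\sqrt{g(y)g(z)}\le\exp\bigl(-|y-z|^2/8\bigr)\,g\Bigl(\frac{y+z}2\Bigr). \tag{4}$$

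*Step 3: concentration.* Write $T(z,s)=S(Ks,s)$. Each coupling enters boundedly many terms of $S$, and $|dK_e/dz_e|\le4R_e$. So $T(\cdot,s)$ is $M$-Lipschitz on $(0,1)^{\bar E}$ for the Euclidean norm, where $M^2=C\sum_{e\in\bar E}R_e^2$.

Fix $s$ and a real $\lambda$. For every $r\ge0$ we have $|\lambda|Mr/2-r^2/8\le\lambda^2M^2/2$. By (4), Prékopa–Leindler therefore applies to
$$u=g\exp(\lambda T),\qquad v=g\exp(-\lambda T),\qquad k=g\exp(\lambda^2M^2/2).$$
Writing $\mathbb E_z$ for integration against $g$, Jensen's inequality and Prékopa–Leindler give
$$\mathbb E_z\exp\bigl(\lambda(T-\mathbb E_zT)\bigr)\le\mathbb E_z\exp(\lambda T)\;\mathbb E_z\exp(-\lambda T)\le\exp(\lambda^2M^2).$$

Flipping one spin of $s$, with $K$ fixed, changes boundedly many bounded terms of $T$. So the bounded differences inequality applies to $s\mapsto\mathbb E_zT(z,s)$. Let $m=\mathbb E[S^\xi\mid R]$, which does not depend on $\xi$. The two estimates combine to give
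$$\mathbb E\bigl[\exp(\lambda(S^\xi-m))\bigm|R\bigr]\le\exp\bigl(\lambda^2(M^2+C|\Lambda|)\bigr). \tag{5}$$

*Step 4: all boundary conditions at once.* There are at most $2^{|\partial\Lambda|}$ choices of $\xi$. Take $\lambda>0$, sum (5) over $\xi$ and over $\pm\lambda$, and apply Jensen's inequality:
$$\mathbb E\bigl[\max_\xi|S^\xi-m|\bigm|R\bigr]\le\frac{(|\partial\Lambda|+1)\log2}{\lambda}+\lambda\bigl(M^2+C|\Lambda|\bigr).$$
Choose $\lambda=\sqrt{|\partial\Lambda|/|\Lambda|}$ and average over $R$, using $\mathbb EM^2\le C|\Lambda|$. ∎

**Proof of Theorem B(2).** For almost every $J$, every infinite-volume ground state $\sigma$ agrees in $\Lambda$ with $\sigma^\xi$, where $\xi$ is its own boundary configuration. Thus
$$\min_\xi S^\xi\le S(J,\sigma)\le\max_\xi S^\xi .$$
Under a law satisfying (M1), $\mathbb ES(J,\sigma)=N_\Lambda\,\mathbb E\phi(J,\sigma)$, where $N_\Lambda\sim|\Lambda|$ is the number of terms in $S$. For two such laws, Proposition 2 gives
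$$|\mathbb E\phi(J,\sigma)-\mathbb E\phi(J,\sigma')|\le\frac{C\sqrt{|\Lambda||\partial\Lambda|}}{N_\Lambda}\longrightarrow0\qquad(L\to\infty).$$
The functions $\phi$ determine the law, so the two laws coincide. In particular $p_e=q_e$ a.s. for every $e$, and (I) fails.

A law satisfying (M1) exists: take any subsequential limit of the joint laws of the couplings and the ground state on tori, with a uniform global sign. ∎

As a by-product, for symmetric unimodal $\nu$ these periodic joint laws converge in every dimension without passing to a subsequence.

## References

1. L.-P. Arguin, C. M. Newman, D. L. Stein, J. Wehr, *Zero-temperature fluctuations in short-range spin glasses*, arXiv:1601.07933 (2016).
2. L.-P. Arguin, C. M. Newman, D. L. Stein, J. Wehr, *Fluctuation bounds for interface free energies in spin glasses*, J. Stat. Phys. 156 (2014), 221–238.
3. M. Aizenman, J. Wehr, *Rounding effects of quenched randomness on first-order phase transitions*, Comm. Math. Phys. 130 (1990), 489–528.
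4. L.-P. Arguin, C. M. Newman, D. L. Stein, *A relation between disorder chaos and incongruent states in spin glasses on $\mathbb Z^d$*, arXiv:1803.02308.
5. C. M. Newman, D. L. Stein, *Ground state excitations and energy fluctuations in short-range spin glasses*, arXiv:2510.27507.
6. J. Wehr, M. Aizenman, *Fluctuations of extensive functions of quenched random couplings*, J. Stat. Phys. 60 (1990), 287–306.
7. B. Maurey, *Some deviation inequalities*, Geom. Funct. Anal. 1 (1991), 188–197.
8. R. J. Gardner, *The Brunn–Minkowski inequality*, Bull. Amer. Math. Soc. 39 (2002), 355–405.
9. C. McDiarmid, *On the method of bounded differences*, in Surveys in Combinatorics 1989, Cambridge University Press, 148–188.
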